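# Minimum Cuts in Sublinear Memory: Accelerated Walks, Decomposition and Analysis

Claude

*Autonomous unpublished manuscript*

**Abstract.** The minimum cut of a graph with $m$ edges can be found in nearly linear time, but the known algorithms of this speed keep a record for every vertex. We show that this is unnecessary when the graph can be read by random access. For every fixed $\delta>0$, we approximate the minimum cut of a weighted graph within a factor $1\pm\varepsilon$, in time $m^{1+\delta}\varepsilon^{-O(1)}$ and with $m^{2/3+\delta}\varepsilon^{-O(1)}$ words of working memory. For integer weights we also compute $\min(\lambda,c)$ exactly, where $\lambda$ is the minimum cut, with $c$ in place of $1/\varepsilon$ in these bounds. The algorithms are based on a random walk accelerated by long jumps that preserve the uniform distribution. Its excursions locate a small set of edges along which the graph is decomposed, and the parts too large to be stored are then contracted without destroying a given small cut.

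## 1 Introduction

Suppose that we are given an undirected graph with $N$ vertices, $m$ edges and edge weights $w$, and that we wish to evaluate

$$\lambda=\min_{\emptyset\neq X\subsetneq V} w(\partial X), \tag{1.1}$$

where $\partial X$ is the set of edges leaving $X$. As far as running time is concerned, the problem is well understood. Karger [17] gave a randomised algorithm with nearly linear running time, and deterministic counterparts are now available [19, 14]; see also the recent work [13]. These methods maintain spanning trees or vertex partitions, and so require memory of order at least $N$. The same is true of streaming algorithms for (1.1) [8, 21], which save memory only on dense graphs. A natural question is whether a sparse graph held in read-only storage can be treated in almost linear time with polynomially less memory.

The difficulty is already present in deciding whether $\lambda>0$. Connectivity can be decided in logarithmic space [1, 22], but slowly. The time–space trade-offs of Broder, Karlin, Raghavan and Upfal [3] and Feige [11] culminated in Kosowski's algorithm [20], which decides $s$–$t$ connectivity with space $S$ in time $\max(N^2/S,m)$, up to logarithms; see [2] for a summary. For a sparse graph and $S=N^{2/3}$, this gives time $N^{4/3}$. For higher connectivity, space-efficient algorithms such as those of [4] use $O(N)$ bits. To our knowledge, no algorithm for (1.1) was known to combine almost linear time with memory $N^{1-\Omega(1)}$ on sparse graphs, even for approximation within a constant factor.

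The trade-offs above use short random walks between stored *landmark* vertices, and are limited by the diffusive behaviour of these walks. A familiar remedy is to add moves which leave the stationary distribution unchanged but travel much further, as in the lifted chains of [5]. Here the additional moves follow shortest paths between sampled vertices, and can be recomputed from either end. They are taken from the bunches of Thorup and Zwick [26], and our bound on the number of moves adapts the hopset analysis of Huang and Pettie [15] and Elkin and Neiman [10].

The acceleration comes at a price, since the faster walk distorts cut values by a polynomial factor. We therefore use it only to find a coarse decomposition of the graph. Exact information is recovered by local flow computations, in the spirit of [12], followed by contraction, as in [19, 23], and tree packing [25].

Our contributions are the following:

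1. a walk whose excursions cover a graph in almost linear time and sublinear memory;
2. a decomposition, computed within the same bounds, whose large parts can be contracted while preserving a given small cut;
3. an exact algorithm for $\min(\lambda,c)$ with time $m^{1+\delta}c^{O(1)}$ and memory $m^{2/3+\delta}c^{O(1)}$ (Theorem 5.1);
4. a $(1\pm\varepsilon)$-approximation of $\lambda$ for polynomially bounded weights, with $1/\varepsilon$ in place of $c$ (Theorem 5.2).

Section 2 fixes the model and collects the known results that we need. The accelerated walk is introduced in Section 3, and the decomposition in Section 4. The main theorems are stated in Section 5. Proofs are given in Section 6 and the Appendix, and Section 7 discusses what remains open.

## 2 Properties of Cuts and Tree Packings

We work with a randomised word RAM with words of $O(\log m)$ bits, and count only writable memory.

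**Assumptions 2.1.**

1. The input graph has no loops or isolated vertices. Its weights are nonnegative integers of size $m^{O(1)}$.
2. The $2m$ half-edges are numbered consecutively, vertex by vertex. Given a half-edge, we can read its vertex, its weight and the opposite half-edge in constant time.

Most of the paper concerns the problem of deciding whether $\lambda<c$, for an integer $c\ge1$. For this purpose we replace each vertex by a path on its half-edges, with edges of weight $c$. We also lower all larger weights to $c$ and omit edges of weight zero. The resulting graph $G=(V,E)$ has $n=2m$ vertices, maximum degree three and weights in $\{1,\dots,c\}$. Its cuts of value less than $c$ correspond exactly to those of the input, and its adjacency lists can be read in constant time.

Fix an integer $J$. Let $k$ be the least power of two with $k^{3J}\ge n$, and put $K=k^J$, so that $K$ is of order $n^{1/3}$. The notation $\tilde O$ hides a power of $c\log n$ whose exponent depends only on $J$. We write

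$$a\lesssim b\quad\text{if}\quad a\le k^{O(1)}\,\tilde O(b),$$

where the exponent of $k$ is an absolute constant. The letter $C$ denotes a sufficiently large constant. "With high probability" means with probability at least $1-n^{-C'}$, for any prescribed constant $C'$.

The cut function is submodular and posimodular. That is, both $w(\partial(X\cap Y))+w(\partial(X\cup Y))$ and $w(\partial(X\setminus Y))+w(\partial(Y\setminus X))$ are at most $w(\partial X)+w(\partial Y)$. We shall also use the following results.

**Proposition 2.2** ([18]). *A connected weighted graph on $N$ vertices has at most $N^{3\alpha}$ cuts of value at most $\alpha$ times the minimum, for every $\alpha\ge1$.*

**Proposition 2.3** ([6, Corollary 7.7]). *Given a graph with $M$ edges and $\eta\in(0,1]$, one can compute in time $O(M^{1+1/J})$ a partition of its vertices with the following properties. At most $O(\eta M)$ edges join different classes, and each class induces a graph of conductance at least $\eta/(\log M)^{O_J(1)}$.*

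In particular, whenever a class is split into $A_1$ and $A_2$,

$$\min(|A_1|,|A_2|)\le \eta^{-1}(\log M)^{O_J(1)}\,|E(A_1,A_2)|. \tag{2.1}$$

This consequence extends to multigraphs by subdividing the edges.

A sequence of spanning trees is a *greedy packing* if each is a minimum spanning tree when every edge is weighted by the number of earlier trees containing it.

**Proposition 2.4** ([25, Theorem 9]). *In a connected unweighted multigraph with $M$ edges and minimum cut $\lambda$, a greedy packing of $\omega(\lambda^7\log^3M)$ trees contains a tree that crosses some minimum cut exactly once.*

**Proposition 2.5** ([24]). *A sum of $t$-wise independent indicators with mean $\mu$ lies in $[\mu/2,3\mu/2]$, except with probability $2e^{-\Omega(\min(t,\mu))}$.*

## 3 Covering properties of the accelerated walk

Throughout this section $F$ is a spanning subgraph of $G$ whose adjacency lists can be read in time $\tilde O(1)$. We ignore the weights and write $d$ for the distance in $F$.

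### 3.1 Construction of the walk

Using a $(C\log n)$-wise independent hash function, choose nested sets

$$V=V_0\supseteq V_1\supseteq\dots\supseteq V_J,$$

where each vertex belongs to $V_i$ with probability $k^{-i}$. Put $\rho_i(v)=d(v,V_i)$, which may be infinite. For $0\le i<J$, two distinct vertices $x,y\in V_i$ in the same component are joined by a *link of level $i$* if

$$2d(x,y)<\min\{\rho_{i+1}(x),\rho_{i+1}(y)\}. \tag{3.1}$$

Let $H$ be the multigraph consisting of $F$ and all the links. It is never stored.

**Lemma 3.1.** *With high probability, $|V_i|\le 2n/k^i$ for all $i$, and the following hold for explicit bounds $D=\tilde O(k)$ and $h=\tilde O(1)$.*

1. *The degrees in $H$ are at most $D$. If $i$ is the largest index with $x\in V_i$, the neighbours of $x$ can be listed in time $\lesssim k^i$.*
2. *If fewer than $c$ edges of $F$ leave a set $X$, then $\tilde O(k^2)$ edges of $H$ leave it.*
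3. *If $T\supseteq V_J$, every vertex whose component meets $T$ is joined to $T$ by a path of at most $h$ edges of $H$.*

We add loops to make $H$ regular of degree $D$. Its random walk then has a symmetric transition matrix and preserves the uniform measure. The expensive moves are made only at rare vertices, so the average cost of a step is $\lesssim1$.

### 3.2 Excursions between landmarks

Let $T_0$ be a prescribed set with $|T_0|\lesssim n/K$, and let $T_1$ contain each vertex independently with probability $1/K$. The set of *landmarks* is $T=V_J\cup T_0\cup T_1$, and is stored. Components which do not meet $T$ play no role below.

An *excursion* from $a\in T$ is a walk on $H$ started at $a$ and stopped at its next visit to $T$. Walks of this kind underlie the vertex sparsifiers of [9]. Set

$$\theta=\frac1{2D^2h},\qquad R=\lceil C\theta^{-1}\log n\rceil\lesssim1 .$$

A *sweep* consists of $R$ independent excursions from each landmark. Their pairs of endpoints form a multigraph $\Gamma$ on $T$.

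Let $\mu_y$ be the law of the first landmark reached by the walk from $y$. Given a partition of $T$ into classes, we call an excursion *crossing* if its ends lie in different classes. A vertex $y\notin T$ is *pure of class $A$* if $\mu_y(A)>1-1/(2D)$, and is *impure* if there is no such class.

**Proposition 3.2.** *A sweep takes expected time $\lesssim n$ and memory $\lesssim n/K$. Adjacent pure vertices have the same class. Moreover, the following hold with high probability.*

1. *Every excursion of the sweep visits $O(K\log n)$ distinct vertices.*
2. *Simultaneously for all partitions of $T$, the number of crossing excursions is at least half its expectation given $H$ and $T$. Two landmarks are connected in $\Gamma$ if and only if they are connected in $F$.*
3. *For a partition chosen independently of the sweep, every impure vertex lies on a crossing excursion, and every pure vertex of class $A$ lies on an excursion starting in $A$.*

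**Corollary 3.3.** *The set $T_0$ can be partitioned according to the components of $F$ in expected time $\lesssim n$ and memory $\lesssim n/K$, with high probability.*

## 4 Decomposition of the graph along small cuts

### 4.1 A coarse decomposition

The first result provides a set of edges, small enough to be stored, after whose removal a small cut can divide a component only very unevenly.

**Proposition 4.1.** *Suppose that $G$ is connected. There is an explicit bound $q\lesssim K^2$ and an algorithm, with time $\lesssim n$ and memory $\lesssim n/K$, which has the following property. For any fixed $X$ with $w(\partial X)<c$, with probability at least $0.9$ it returns a nonempty edge set $B$ such that $|B|\lesssim n/K$ and*

$$\min(|P\cap X|,|P\setminus X|)\le q\quad\text{for every component $P$ of } G-B. \tag{4.1}$$

### 4.2 Local cuts

Let $F$ be a spanning subgraph of $G$, now with its weights, and let $Z$ be a set of *sinks*. For $v\notin Z$ define

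$$\kappa(v)=\min\{w(\partial_FY): v\in Y,\ Y\cap Z=\emptyset\}. \tag{4.2}$$

By submodularity there is a smallest minimiser $M(v)$, which is connected, and a largest one. Let $U(v)$ be the component of $v$ in the subgraph induced by the largest minimiser. Then $U(v)$ is itself a minimiser, and contains every connected minimiser. Put $\ell=\lceil C(c+\log n)\rceil$.

**Lemma 4.2.** *Let $Z$ contain each vertex independently with probability $1/(2s)$, independently of $F$. With high probability, for every $v\notin Z$ one can decide in time $\tilde O(s)$ whether $\kappa(v)<c$. If so, one can compute $U(v)$ in the same time, and $|U(v)|\le\ell s$.*

### 4.3 Refinement of the decomposition

Set $s_j=Kk^j$, let $j_*$ be the least index $j\ge0$ with $s_j\ge q$, and put $Q=\ell s_{j_*}\lesssim K^2$. If $2\ell Q\ge n$, then $n\lesssim K^2$ and the entire graph fits within our memory bound. We therefore suppose that $2\ell Q<n$, which implies $j_*\le2J$. Cuts with a small side will be detected directly, so that we may work under the following hypothesis.

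**Assumptions 4.3.** The graph $G$ is connected, and $w(\partial Y)\ge c$ whenever $1\le|Y|\le Q$.

Given an edge set $B$, call a vertex set $Y$ *$B$-loose* if $w(\partial Y\setminus B)<c$. The smaller side of a component in (4.1) is $B$-loose. The next result removes all such sets from the large components.

**Proposition 4.4.** *Suppose that Assumptions 4.3 hold, and let $j\le j_*$. Given $B$, one can compute $B'\supseteq B$ such that, with high probability, every vertex of a $B$-loose set of size at most $s_j$ lies in a component of $G-B'$ of size at most $\ell s_j$. Moreover $|B'|=\tilde O(|B|+n/K)$, the time is $\tilde O(K|B|+nk^2)$ and the memory is $\tilde O(|B|+n/K+s_j)$.*

**Remark 4.5.** A search of size $q$ from every endpoint of $B$ would cost about $nK$. The proof avoids this by using these endpoints only for searches of size about $K$. Larger loose sets are found from random vertices inside them.

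It remains to treat a graph whose components can be loaded one at a time.

**Proposition 4.6.** *Let $G^*$ be a connected graph with $O(n)$ vertices and edges and weights in $\{1,\dots,c\}$, and let $B^*$ be a stored nonempty edge set. Suppose that each component of $G^*-B^*$ has $O(Q)$ vertices and edges, and can be loaded from a stored representative in time $\tilde O(1)$ times its size. Then one can decide whether $G^*$ has a cut of value less than $c$, in time $\tilde O(n)$ and memory $\tilde O(|B^*|+Q)$.*

## 5 Time and memory estimates for the minimum cut

We can now state the main results. In both, the exponents hidden in $O(1)$ depend on $\delta$.

**Theorem 5.1.** *Suppose that Assumptions 2.1 hold, and fix $\delta>0$. There is a randomised algorithm which, given an integer $c\ge1$, computes $\min(\lambda,c)$ with probability at least $1-1/m$. It runs in time $O(m^{1+\delta}c^{O(1)})$ and uses $O(m^{2/3+\delta}c^{O(1)})$ words of working memory.*

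**Theorem 5.2.** *Suppose that Assumptions 2.1 hold, and fix $\delta>0$. There is a randomised algorithm which, given $\varepsilon\in(0,1)$, returns $\hat\lambda$ satisfying*

$$(1-\varepsilon)\lambda\le\hat\lambda\le(1+\varepsilon)\lambda$$

*with probability at least $1-1/m$. It runs in time $O(m^{1+\delta}\varepsilon^{-O(1)})$ and uses $O(m^{2/3+\delta}\varepsilon^{-O(1)})$ words of working memory.*

An unweighted graph satisfies $\lambda\le2m/N$. Theorem 5.1 therefore has the following consequence.

**Corollary 5.3.** *For every fixed $\delta>0$, the edge connectivity of an unweighted graph with $m=N^{1+o(1)}$ can be computed exactly, with probability at least $1-1/m$, in time $N^{1+\delta}$ and memory $N^{2/3+\delta}$.*

## 6 Proofs of the main results

We first treat the walk, then the decomposition, and finally assemble the algorithm. The sampling argument for Theorem 5.2 is given in the Appendix.

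### 6.1 Properties of the accelerated walk

*Proof of Lemma 3.1.* Put $L=\lceil C\log n\rceil$ and $b=2Lk$. By Proposition 2.5, with high probability the bounds on $|V_i|$ hold, as do the following statements for all $v$ and $i<J$. Among the first $Lk^{i+1}$ vertices of a breadth-first search from $v$, at most $b$ belong to $V_i$. At least one belongs to $V_{i+1}$, unless the search exhausts the component earlier.

It follows that the bunch

$$\beta_i(v)=\{x\in V_i:d(v,x)<\rho_{i+1}(v)\}$$

has at most $b$ elements. The bunch, its distances from $v$ and the value $\rho_{i+1}(v)$ can be found in time $\tilde O(k^{i+1})$.

1. Every link of level $i$ at $x$ ends in $\beta_i(x)$. We can thus take $D=3+Jb$, and check (3.1) by one further search from each element of the bunch.

2. Consider a link $xy$ of level $i$ leaving $X$. A shortest path from $x$ to $y$ uses an edge of $F$ leaving $X$. If $u$ is an endpoint of this edge, then
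$$\rho_{i+1}(u)\ge\rho_{i+1}(x)-d(x,y)>d(x,y),$$
so $x,y\in\beta_i(u)$. There are at most $cJb^2$ such links.

3. Call two vertices *close* if their distance in $H$ is $\tilde O(1)$. We prove the following statements by induction on $i\le J$.

   - $(\mathrm I_i)$ Vertices $u,v$ in the same component are close if $d(u,v)\le\max\{1,12^{-i}\rho_i(u)\}$.
   - $(\mathrm{II}_i)$ If $\rho_i(u)<\infty$, then $u$ is close to each of its nearest vertices in $V_i$.

   The statement $(\mathrm I_0)$ is immediate. To deduce $(\mathrm{II}_i)$ from $(\mathrm I_i)$, follow a shortest path from $u$ to a nearest vertex of $V_i$. At remaining distance $r$ we have $\rho_i=r$, so $(\mathrm I_i)$ allows us to advance by at least $12^{-i}r/2$. Hence $O(12^i\log n)$ applications suffice.

   To prove $(\mathrm I_{i+1})$, put $a=12^id(u,v)$ and suppose that $\rho_{i+1}(u)\ge12a$. If $\rho_i(u)\ge a$, apply $(\mathrm I_i)$. Otherwise let $x$ and $y$ be vertices of $V_i$ nearest to $u$ and $v$, respectively. Then $d(u,x)<a$, $d(v,y)<2a$ and $d(u,y)<3a$. Consequently
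$$d(x,y)<4a,\qquad \rho_{i+1}(x),\ \rho_{i+1}(y)>9a .$$
Thus $x$ and $y$ are equal or linked, and $(\mathrm{II}_i)$ completes the induction.

   The claim now follows from $(\mathrm{II}_J)$ if $\rho_J(u)<\infty$, and from $(\mathrm I_J)$ otherwise. ∎

*Proof of Proposition 3.2.* Let $\nu$ be the sum, over $a\in T$, of the laws of an excursion from $a$. Since the uniform measure is stationary, the cycle formula for Markov chains shows that the $\nu$-integral of the number of steps taken from any given vertex equals one. By Lemma 3.1, the expected time of a sweep is therefore

$$\lesssim R\sum_{i=0}^J|V_i|\,k^i\lesssim n .$$

We store only $T$, $\Gamma$, the current search and the distinct vertices of the current excursion.

For part 1, prepare $R$ unstopped walks from every vertex before choosing $T_1$. With high probability, each of them meets $T_1$ among its first $CK\log n$ new vertices, if it visits that many.

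For $y\notin T$, let $g(y)$ be the expected number of visits to $y$ by the walk from $y$ before it reaches $T$. This is $D$ times the effective resistance between $y$ and $T$, so $g(y)\le Dh$. For $A\subseteq T$, the walk from $y$ enters $T$ in $A$ before returning to $y$ with probability $\mu_y(A)/g(y)$. Reversing the part of an excursion that precedes its first visit to $y$, we obtain

$$\nu(\text{start in }A,\ \text{visit }y,\ \text{end in }A')=\frac{\mu_y(A)\mu_y(A')}{g(y)}. \tag{6.1}$$

If $y$ is impure, the crossing excursions through $y$ thus have measure

$$\frac{1-\sum_A\mu_y(A)^2}{g(y)}\ge\frac{1-\max_A\mu_y(A)}{Dh}\ge\theta .$$

If $y$ is pure of class $A$, the excursions from $A$ through $y$ have measure $\mu_y(A)/g(y)\ge\theta$. A sweep misses a family of measure at least $\theta$ with probability at most $e^{-R\theta}$. This proves part 3.

Next let $y$ be pure, and let $z$ be a neighbour which is either pure of class $A'$ or a landmark in $A'$. Then $\mu_y(A')\ge\mu_z(A')/D>1/(2D)$, so $y$ is also of class $A'$.

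Now split the landmarks of one component into two nonempty classes. Either the component contains an impure vertex, or, by the preceding observation, two landmarks of different classes are adjacent. In both cases the crossing excursions have $\nu$-measure at least $\theta$.

The number of crossing excursions in a sweep is a sum of independent indicators, with mean at least $R\theta\ge C\log n$. Apply Chernoff's bound, together with Proposition 2.2 for the weighted graph on $T$ defined by $\nu$. With high probability, every such cut receives at least half its expectation. This gives the statement about connectivity. Summing over classes and components gives the rest of part 2. ∎

Corollary 3.3 follows by computing the components of $\Gamma$.

### 6.2 The coarse decomposition

*Proof of Proposition 4.1.* Take $F=G$ and $T_0=\emptyset$, and perform a sweep. Apply Proposition 2.3 to its graph $\Gamma$, with $\eta=1/K$. We obtain a partition of $T$ for which $\lesssim n/K^2$ excursions are crossing.

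Perform a second, independent sweep. Let $B$ consist of the edges incident to a landmark or to a vertex on a crossing excursion of this second sweep. By Proposition 3.2(2), the expected number of these excursions is $\lesssim n/K^2$. Markov's inequality and Proposition 3.2(1) give $|B|\lesssim n/K$ with probability at least $0.98$. By Proposition 3.2(3), every component of $G-B$ is either a single vertex or consists of pure vertices of a single class.

Fix $X$ with $w(\partial X)<c$. By Lemma 3.1(2) and the cycle formula, the expected number of excursions in the two sweeps which meet both $X$ and its complement is $\lesssim1$. With probability at least $0.98$, the actual number is also $\lesssim1$. Then (2.1) yields

$$\sum_A\min(|A\cap X|,|A\setminus X|)\lesssim K. \tag{6.2}$$

For each class $A$, call the side of the cut containing fewer of its landmarks the *minority side* of $A$, breaking ties arbitrarily. Consider a pure vertex of class $A$ on the minority side of $A$. It lies on an excursion of the second sweep which starts in $A$. This excursion either starts at one of the landmarks counted in (6.2), or meets both sides of the cut.

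There are $\lesssim K$ such excursions in total, each with $O(K\log n)$ distinct vertices. Hence $\lesssim K^2$ pure vertices lie on the minority side of their class, which proves (4.1). Aborting the computation when it exceeds a large constant times its bound on expected time makes the time bound deterministic. ∎

### 6.3 Local cuts and refinement

*Proof of Lemma 4.2.* Compute a flow from $v$ to $Z$ by unit augmentations. Each augmenting path is found by a breadth-first search in the residual graph, stopped at the first sink. If $c$ augmentations succeed, then $\kappa(v)\ge c$. Otherwise the last search exhausts the set $M(v)$. The largest minimiser is then the set of vertices from which $Z$ cannot be reached in the residual graph.

Starting from $M(v)$, take an unmarked neighbour $u$ of the current set, and search from $u$ in the residual graph outside this set. If the search reaches a sink, mark $u$. Otherwise add all the vertices found. When every neighbour is marked, the current set is $U(v)$. The marked vertices are ends of distinct edges of a minimum cut in (4.2), so there are fewer than $c$ of them.

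Thus at most $2c$ searches end at a sink, and the remaining searches visit disjoint sets. Reveal membership in $Z$ only when a vertex is first examined. Each new vertex is a sink with probability $1/(2s)$, and at most $2c$ sinks are found. With high probability, at most $\ell s$ distinct vertices are therefore examined. A union bound over $v$ completes the proof. ∎

The proof of Proposition 4.4 uses the following procedure, which we call a *pass at scale $s$*. Fix $F=G-B$ and an initial set $B'\supseteq B$, and choose fresh sinks as in Lemma 4.2. Call a component of $G-B'$ *large* if it has more than $\ell s$ vertices. We process a sequence of vertices. A vertex $v$ is *selected* if it is not a sink, its current component is large, and $\kappa(v)<c$. In this case we add the edges $\partial_FU(v)$ to $B'$.

The graph $F$ and the function $\kappa$ remain fixed during the pass. Processing a vertex takes time $\tilde O(s)$. A selection adds fewer than $c$ edges, and afterwards no vertex of $U(v)$ lies in a large component.

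**Lemma 6.1.** *If distinct vertices $u$ and $v$ are selected in the same pass and $\kappa(u)=\kappa(v)$, then $M(u)\cap M(v)=\emptyset$.*

*Proof.* Suppose that $u$ is selected first. Then $v\notin U(u)$, and so $v\notin M(u)$. If $u\in M(v)$, then $M(v)$ is a connected minimiser for $u$. It would then be contained in $U(u)$, which is impossible.

Hence $M(u)\setminus M(v)$ and $M(v)\setminus M(u)$ are admissible in (4.2) for $u$ and $v$, respectively. By posimodularity both are minimisers. The minimality of $M(u)$ gives the claim. ∎

*Proof of Proposition 4.4.* We argue by induction on $j$. For each vertex that belongs to a $B$-loose set of size at most $s_j$, fix one such set as its *witness*. A given witness avoids the sinks of a pass at scale $s_j$ with probability at least $1/2$. Among $C\log n$ independent passes, every witness therefore avoids the sinks of at least one, with high probability.

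*The case $j=0$.* Perform $C\log n$ passes at scale $s_0$, each starting from $B'=B$, and return the union of the resulting edge sets. In each pass we process every endpoint of $B'$ once, including those created during the pass.

By Assumptions 4.3, every nonempty $B$-loose set of size at most $Q$ contains an endpoint of $B$. This applies to $M(v)$ and $U(v)$ whenever $\kappa(v)<c$. By Lemma 6.1, a pass therefore makes at most $2c|B|$ selections, which gives the bounds on size and time.

Suppose that, at the end of a pass, a vertex $v$ with $\kappa(v)<c$ lies in a large component. Follow a path inside $U(v)$ from $v$ to an endpoint of $B$, and stop at the first endpoint $t$ of $B'$. Then $t$ lies in the same large component as $v$. Since $t\in U(v)$, it is not a sink and $\kappa(t)<c$. Components only shrink, so $t$ was selected when it was processed. This is a contradiction.

Every vertex of a witness that avoids the sinks has $\kappa<c$. The case $j=0$ follows.

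*The inductive step.* For $j\ge1$ we proceed in three stages.

1. Apply the algorithm for $j-1$ to $B$, obtaining $B_1$.
2. Perform $C\log n$ passes at scale $s_j$, with $F=G-B$, each starting from $B'=B_1$. In each pass, process $\lceil C(ck+\log n)\,n/s_{j-1}\rceil$ independent uniformly random vertices. Let $B_2$ be the union of the resulting edge sets.
3. Apply the algorithm for $j-1$ to $B_2$, and return the result.

By the first stage, a vertex $v$ selected in the second stage belongs to no $B$-loose set of size at most $s_{j-1}$. In particular $|M(v)|>s_{j-1}$. By Lemma 6.1, a pass makes at most $cn/s_{j-1}\le cn/K$ selections.

Let $Y$ be a witness, and consider a pass whose sinks avoid $Y$. If $v\in Y$ is selected, then $M(v)\cup Y$ is admissible in (4.2). Submodularity gives

$$w(\partial_F(M(v)\cap Y))\le w(\partial_FY)<c .$$

Thus $M(v)\cap Y$ is $B$-loose, and so has more than $s_{j-1}$ vertices. Since $|Y|\le ks_{j-1}$, Lemma 6.1 shows that at most $ck$ vertices of $Y$ are selected.

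On the other hand, a vertex of $Y$ in a large component is always selected when it is drawn. As long as there are more than $s_{j-1}$ such vertices, each draw produces a selection in $Y$ with probability at least $s_{j-1}/n$. This is similar to the sampling argument of Clarkson [7]. By Chernoff's bound, with high probability the set $Y'$ of vertices of $Y$ in large components of $G-B_2$ satisfies $|Y'|\le s_{j-1}$.

The set $Y'$ is the intersection of $Y$ with a union of components of $G-B_2$. Hence $\partial Y'\setminus B_2\subseteq\partial Y\setminus B$, and $Y'$ is $B_2$-loose. The third stage therefore places its vertices in components of size at most $\ell s_{j-1}$, as required.

The second stage takes time $\tilde O(nk^2)$, adds $\tilde O(n/K)$ edges, and stores $\tilde O(n/K)$ sinks. The recursion has at most $2^{2J}$ calls with $j=0$, each of which multiplies the number of edges by $\tilde O(1)$. The stated bounds follow. ∎

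### 6.4 Tree packing in small memory

*Proof of Proposition 4.6.* Replace each edge of weight $w$ by $w$ parallel edges. We construct a greedy packing of $\lceil c^7\log^4n\rceil$ trees, breaking ties by edge number. By Proposition 2.4, it suffices to evaluate all cuts that cross one of these trees exactly once. The compression used below is similar to that of the distributed algorithm in [27].

Call the components of $G^*-B^*$ *pieces*, and the endpoints of $B^*$ *terminals*. Every piece contains a terminal.

*Constructing the trees.* Suppose that the restrictions of the earlier trees to any piece can be reconstructed. Load each piece in turn, compute the current edge weights, and find its minimum spanning tree. By the cycle rule, no other edge of the piece belongs to the next tree of the packing.

Prune non-terminal leaves repeatedly. Then replace each maximal path whose internal vertices are non-terminals of degree two by its heaviest edge. Every edge discarded in these two operations belongs to the next tree, since it is not the heaviest edge of any remaining cycle.

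The compressed pieces and $B^*$ form a graph of size $\tilde O(|B^*|)$. We compute its minimum spanning tree and store the list of rejected edges. These lists allow us to reconstruct all the trees on a piece, in order, in time $\tilde O(1)$ times its size.

*Evaluating the cuts.* Fix one of the trees. The value of the cut defined by a tree edge $e$ is the number of edges of $G^*$ whose path in the tree contains $e$. Form the *skeleton* of the tree by pruning non-terminal leaves and suppressing non-terminals of degree two. It has size $O(|B^*|)$ and can be computed piece by piece. Each of its edges represents an edge of $B^*$ or a path inside one piece.

Put $S=|B^*|+Q$, and group the pieces into $O(1+n/S)$ batches of size $\tilde O(S)$. For each batch, expand the skeleton in full on the pieces of that batch. For every edge inside these pieces, add one along its tree path. Lowest common ancestors and subtree sums give all the resulting counts in time $\tilde O(S)$. The counts on unexpanded skeleton edges are accumulated in stored counters. The edges of $B^*$ are treated as one further batch, with no expansion.

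A tree path whose ends are terminals or lie outside a given piece meets that piece in entire skeleton edges. We may therefore go through the batches a second time, recompute each batch's own counts, and add the stored counter of each skeleton edge along the path that it represents. This gives every cut value, in total time $\tilde O(n)$. ∎

### 6.5 The exact algorithm

*Proof of Theorem 5.1.* We first decide whether $\lambda<c$. If $2\ell Q\ge n$, we load $G$ and apply [17]. Otherwise we proceed as follows.

1. *Cuts with a small side.* For each power of two $s<2Q$, apply Lemma 4.2 with $F=G$ from $\lceil C(n/s)\log n\rceil$ random vertices. Each trial uses fresh sinks, revealed as needed. If a trial returns a set of at most $\ell s<n$ vertices, we have found a cut of value less than $c$.

   Conversely, suppose that $w(\partial Y)<c$ and $s/2<|Y|\le s$. A trial starts in $Y$ and has no sink in $Y$ with probability at least $s/(4n)$, so some cut is found with high probability. This step takes time $\tilde O(n)$ and memory $\tilde O(Q)$.

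2. *Connectivity.* If no cut was found, every component has more than $Q$ vertices, and so meets $T_1$ with high probability. One sweep then decides whether $G$ is connected. If it is not, we stop. From now on Assumptions 4.3 hold.

3. *Decomposition.* Compute $B$ by Proposition 4.1. Apply Proposition 4.4 with $j=j_*$ to obtain $B^*$, where $|B^*|\lesssim n/K$.

4. *Contraction.* Use Corollary 3.3 to group the endpoints of $B^*$ according to the components of $G-B^*$. Every component contains such an endpoint. One breadth-first search in each component, stopped after $Q+1$ vertices, determines whether it has more than $Q$ vertices. These searches are disjoint and take total time $\tilde O(n)$. Let $G^*$ be obtained by contracting each component with more than $Q$ vertices to a single vertex and discarding loops.

5. *Tree packing.* If $G^*$ is a single vertex, answer that $\lambda\ge c$. Otherwise apply Proposition 4.6.

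Every cut of $G^*$ is a cut of $G$. Conversely, fix a cut $X$ of $G$ of value less than $c$, and suppose that (4.1) holds. For each component $P$ of $G-B$, the smaller of $P\cap X$ and $P\setminus X$ is $B$-loose and has at most $q\le s_{j_*}$ vertices. By Proposition 4.4, it meets no contracted component. Each contracted component therefore lies on one side of $X$, and the cut survives in $G^*$.

The answer is thus correct with probability at least $2/3$. Aborting any run that exceeds the resource bounds, we have time $\lesssim n$ and memory $\lesssim n/K+K^2\lesssim n^{2/3}$. We reduce the error probability by majority vote, and repeat for the thresholds $1,\dots,c$. Since $k=O(n^{1/(3J)})$ and the exponent of $k$ in $\lesssim$ is absolute, the theorem follows by taking $J$ large enough in terms of $\delta$. ∎

## 7 Discussion

We have shown that a minimum cut value can be approximated to any fixed accuracy, and computed exactly when it is small, in almost linear time and polynomially sublinear memory. The memory is sublinear in the number of vertices when $m\le N^{3/2-\Omega(1)}$. For denser graphs, the streaming algorithms cited in the introduction use less.

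Several questions remain. The exponent $2/3$ results from balancing the $n/K$ stored edges against the bound $K^2$ in (4.1), and we have no reason to believe that it is optimal. Our exact algorithm depends polynomially on the cut value, so it does not give almost linear time for arbitrary weights. Finally, the exponents of $c$ and $1/\varepsilon$ grow rapidly as $\delta$ decreases, and we have made no attempt to optimise them.

## A Sampling with limited independence

We reduce Theorem 5.2 to Theorem 5.1 by the edge sampling of Karger [16]. Since there is no room to store the sample, it must be described by a few hash functions.

*Proof of Theorem 5.2.* By Theorem 5.1 with $c=1$, we may suppose that $\lambda>0$. Let $\eta\in(\varepsilon/16,\varepsilon/8]$ be a power of two, and let $r$ be a power of two of order $C\eta^{-3}\log^2m$. Put $c=4\eta r$.

Let $\gamma\ge1$ be a power of two not exceeding the total weight. In one *round*, keep each edge with probability $\eta\min(w_e,4\gamma)/\gamma$, using a pairwise independent hash function. Perform $r$ independent rounds, and let $G_\gamma$ be the graph in which the weight of an edge is the number of rounds that keep it. Any such weight can be recomputed in time $O(r)$. Using Theorem 5.1, we evaluate

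$$\hat\lambda_\gamma=\frac{\gamma}{\eta r}\min\{\lambda(G_\gamma),c\}.$$

*Upper bound.* We claim that

$$\hat\lambda_\gamma\le\lambda+\eta\gamma. \tag{A.1}$$

This is immediate if $\lambda\ge4\gamma$. Otherwise, the weight in $G_\gamma$ of a fixed minimum cut has mean $\eta r\lambda/\gamma$ and variance at most $4\eta r$. By Chebyshev's inequality, (A.1) fails with probability at most $4/(\eta^3r)$. It therefore holds for all $O(\log m)$ values of $\gamma$ with probability at least $0.9$.

*Lower bound.* Suppose that $\lambda/2<\gamma\le4\lambda$, and put $p=\eta\lambda/\gamma\in[\eta/4,2\eta)$. The number of edges of any given cut kept in one round has mean at least $p$ and variance at most its mean. By the second moment inequality, the round crosses the cut with probability at least

$$\frac{p}{1+p}\ge\max\{(1-2\eta)p,\ \eta/5\}.$$

Apply this to the components formed by the earlier rounds. Each new round multiplies the expectation of the number of components minus one by at most $1-\eta/10$. Hence any $r_0=O(\eta^{-1}\log m)$ rounds form a connected graph with high probability.

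Divide the rounds into two halves. With high probability, each half has minimum cut at least $\lfloor r/(2r_0)\rfloor$. By Proposition 2.2, each half then has at most $m^{O(\log m)}$ cuts of weight less than $c$.

Condition on one half, and consider one of its cuts of weight less than $c$. By Chernoff's bound, at least $(1-3\eta)pr/2$ rounds of the other half cross this cut, except with probability $\exp(-\Omega(\eta^3r))$. Our choice of $r$ permits a union bound over all these cuts, and over the two halves. A cut of weight less than $c$ in $G_\gamma$ has weight less than $c$ in both halves, and so has total weight at least $(1-3\eta)pr$. Since also $c\ge pr$, we conclude that

$$\hat\lambda_\gamma\ge(1-3\eta)\lambda \tag{A.2}$$

with high probability.

*Choice of $\gamma$.* Return $\hat\lambda_\gamma$ for the largest $\gamma$ such that $\hat\lambda_\gamma\ge\gamma/2$. By (A.2), the power of two in $(\lambda/2,\lambda]$ satisfies this condition. By (A.1), every $\gamma$ satisfying it is at most $4\lambda$. The returned value therefore lies between $(1-3\eta)\lambda$ and $(1+4\eta)\lambda$, with probability at least $2/3$.

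Taking the median of $O(\log m)$ repetitions gives the required probability. The resource bounds follow from Theorem 5.1, applied with $\delta/2$. ∎
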